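# A mathematical analysis of the Schwarzian regime of the Sachdev–Ye–Kitaev model

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper concerns the large-$N$ Sachdev–Ye–Kitaev model at low temperature, for a fixed even interaction order $q\ge4$. We first show that its Dyson equation, set on the imaginary axis, has a linearization which obeys a maximum principle at every temperature. We then compute the first correction to the conformal Green's function and prove that its amplitude is positive. Finally, we prove that the specific heat is asymptotically linear in the temperature, and that the quadratic action of the reparametrization modes is the Schwarzian one. The same constant, given by the relation of Maldacena and Stanford, appears in both statements.

**Contents.** 1. Introduction. 2. Setting the stage. 3. Operators arising in the linearized Dyson equation. 4. The Schwarzian regime. 5. Conclusion. 6. Proofs.

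## 1 Introduction

The Sachdev–Ye–Kitaev (SYK) model [10, 14] describes $N$ Majorana fermions coupled $q$ at a time by independent Gaussian coefficients. Much of the interest in it comes from a prediction of Kitaev [10] and of Maldacena and Stanford [12], developed in [9, 11]. At large inverse temperature $\beta$, the model should be governed by the Schwarzian action
$$-NC\int_0^\beta \mathrm{Sch}\big(\tan(\pi\varphi/\beta),\tau\big)\,d\tau$$
for a reparametrization $\varphi$ of the thermal circle. The same action describes near-extremal black holes. For the limiting pressure $p(\beta)=\lim N^{-1}\mathbb E\log\mathrm{Tr}\,e^{-\beta H_N}$, the prediction reads
$$\boxed{\ p(\beta)=e_0\beta+s_0+\frac{2\pi^2C}{\beta}+o(\beta^{-1}),\qquad C>0.\ }$$
The arguments given for it are matched asymptotic expansions. They involve an amplitude $\alpha$ which the infrared analysis leaves undetermined, and which is obtained numerically or at large $q$.

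The mathematical study of the model is recent. The global spectrum was analyzed in [5], the quenched and annealed free energies were compared in [1], and the ground state energy was bounded in [2]. The existence of $p(\beta)$ was proved for small $\beta$ in [6]. He [8] then proved that, for every $\beta$, the pressure is given by the solution of a self-consistent Dyson equation. He also identified the ground state energy, and computed the pressure explicitly when $q$ grows with $N$. At fixed $q$, these results give $p(\beta)=e_0\beta+o(\beta)$. We know of no earlier proof of the Schwarzian term at fixed $q\geq4$.

There are two obstacles. First, low temperature is the strong coupling limit of the Dyson equation, so no small parameter is available. Second, $\alpha$ depends on the solution at all time scales, and one has to prove that it does not vanish.

Our starting point is the treatment of the $\mathrm{GW}^0$ equations by Cancès, Gontier and Stoltz [3]. There, the self-energy is a pointwise product of kernels in the time domain, and the Dyson equation is continued analytically to an imaginary frequency axis. On that axis the spectral representations have signs, and the kernel product respects them. In [3], this setting leads to a contraction at weak coupling. We show that, for the SYK model, the same signs lead to a *maximum principle at every coupling*. The problem can then be handled with barriers and a weak Harnack inequality, as for nonlocal elliptic equations [15].

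We obtain three results:

- the correction of order $1/\beta$ to the Green's function, with $\alpha>0$ (Theorem 11);
- the linear specific heat and the boxed expansion (Theorem 12), with a consequence for the eigenvalues of $H_N$ (Corollary 13);
- the Schwarzian action at quadratic order, with the same constant $C$ (Theorem 14).

The formulas themselves are those of [12]. The idea of pairing a decaying with a growing infrared mode is in [11]. The conformal leading order, predicted in [13, 14], serves only as an intermediate step, which we prove for completeness. We do not evaluate the residual entropy $s_0$, for which see [7, 12].

Section 2 introduces the Dyson equation, Section 3 studies its linearization, and Section 4 states the main results. The proofs are gathered in Section 6.

## 2 Setting the stage

### 2.1 Some notation

We fix an even integer $q\ge4$ and set $\Delta=1/q$. All estimates are uniform in $\beta\ge\beta_0$, with $\beta_0$ large. The constants $c,K>0$, and those implicit in $\lesssim$ and $\asymp$, depend only on $q$ and on fixed indices. We write
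$$\omega_1=\pi/\beta,\qquad \theta=\omega_1\tau,\qquad \ell(\tau)=\omega_1^{-1}\sin\theta .$$

Let $\mathcal F$ be the space of real functions $\phi$ on $(0,\beta)$ such that $\phi(\beta-\tau)=\phi(\tau)$ and $\ell\phi$ is integrable. They are extended to $\mathbb R$ as odd, $\beta$-antiperiodic functions, and $\phi(0)$ means $\phi(0^+)$. By symmetry, pointwise estimates are written on $(0,\beta/2]$, where $\ell\asymp\tau$.

The Matsubara frequencies are $\omega=k\omega_1$ with $k$ odd and positive. We set
$$\widehat\phi(\omega)=\int_0^\beta\phi(\tau)\sin\omega\tau\,d\tau,\qquad \langle\phi,\chi\rangle=\int_0^\beta\phi\chi .$$
For square integrable functions, $\langle\phi,\chi\rangle=\frac2\beta\sum_\omega\widehat\phi\,\widehat\chi$.

### 2.2 Lehmann kernels

A *Lehmann kernel* is a function $f=\int k_E\,\rho_f(dE)$, where $\rho_f$ is a finite positive measure on $[0,\infty)$ and
$$k_E(\tau)=\frac{\cosh E(\beta/2-\tau)}{2\cosh(\beta E/2)},\qquad \widehat{k_E}(\omega)=\frac{\omega}{\omega^2+E^2}.$$
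The last formula continues $\widehat f$ analytically to $\mathrm{Re}\,\omega>0$.

**Lemma 1.** *A product of Lehmann kernels is a Lehmann kernel. A Lehmann kernel $f$ satisfies, on $(0,\beta/2]$,*
$$0\le(-1)^jf^{(j)}(\tau)\lesssim\tau^{-j}f(\tau/2),\qquad f(\tau)\lesssim\omega\widehat f(\omega)\quad\text{if }\omega\ge1/\tau .$$
*At Matsubara frequencies, $\widehat f(\omega)\le2\omega\int_0^{\min(\pi/\omega,\beta/2)}\tau f(\tau)\,d\tau$.*

### 2.3 The model and its Dyson equation

Let $N$ be even, and let $\psi_1,\dots,\psi_N$ be Hermitian matrices of size $2^{N/2}$ with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. The Hamiltonian is
$$H_N=\Big(\frac{(q-1)!}{2^qN^{q-1}}\Big)^{1/2}\sum_{i_1<\dots<i_q}J_{i_1\dots i_q}\;i^{q/2}\psi_{i_1}\cdots\psi_{i_q},$$
where the $J_{i_1\dots i_q}$ are independent standard Gaussian variables. The following theorem, rescaled here to a circle of length $\beta$, is our only input on the model.

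**Theorem 2** (He [8, Theorem 1.1(i) and Lemma 2.4]). *For every $\beta>0$, there is a unique Lehmann kernel $G=G_\beta$ with $G(0)=1/2$ such that, at all Matsubara frequencies,*
$$1/\widehat G(\omega)=\omega+\widehat\Sigma(\omega),\qquad \Sigma=G^{q-1}.\tag{1}$$
*The map $\beta\mapsto G_\beta(\beta\,\cdot)$ is continuous in $C[0,1]$. The limit $p(\beta)$ exists, with $p(0)=\frac12\log2$ and $p'(\beta)=\Delta\int_0^\beta G^q$.*

**Proposition 3** (A priori estimates). *The measure $\rho_G$ has a finite second moment, so that $G\in C^2[0,\beta]$. Equation (1) holds for all $\omega>0$, and $-G'(0)=\int_0^\beta G^q$. Moreover, at Matsubara frequencies and for $E\ge1/\beta$,*
$$G\asymp(1+\tau)^{-2\Delta},\quad \widehat G\asymp\frac1{\omega+\omega^{1-2\Delta}},\quad \rho_G([0,E])\lesssim E^{2\Delta},\quad\rho_\Sigma([0,E])\lesssim E^{2-2\Delta}.$$

### 2.4 The conformal solution

In this subsection $\beta=\pi$, so that $\tau=\theta$ and $\omega=k$. Set
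$$\mu(s)=2\Gamma(1+s)\cos(\pi s/2),\qquad\text{so that}\quad \mu(s)\mu(-1-s)=2\pi .$$

Let $\phi$ be smooth on $(0,\pi)$ and equal to $\theta^sh(\theta)$ near $0$, with $h$ smooth and $s\notin\{-2,-3,\dots\}$. We define $\widehat\phi(k)$ by analytic continuation of $\int_0^\pi\sin^z\!\theta\,\phi\sin k\theta\,d\theta$ to $z=0$. By the same continuation, the sine series of $\phi$ sums to $\phi$ in $\mathcal D'(0,\pi)$. The classical endpoint expansion [4, §2.8] gives
$$\widehat\phi(k)=h(0)\mu(s)k^{-1-s}+O(k^{-2-\mathrm{Re}\,s}),\tag{2}$$
locally uniformly in $s$. The same holds for functions antisymmetric about $\pi/2$, with $k$ even.

Cauchy's integral
$$I_s(k):=\int_{-\pi/2}^{\pi/2}\cos^s\!x\,\cos kx\,dx=\frac{\pi2^{-s}\Gamma(1+s)}{\Gamma(1+\frac{s+k}2)\Gamma(1+\frac{s-k}2)}\tag{3}$$
and Stirling's series give, for odd $k$,
$$\widehat{\sin^s}(k)=\frac{\mu(s)}{2^{1+s}}\frac{\Gamma(\frac{k-s}2)}{\Gamma(1+\frac{k+s}2)}=\mu(s)k^{-1-s}\big(1+c_sk^{-2}+O(k^{-4})\big).\tag{4}$$

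For general $\beta$, we now define
$$G_c=b\,\ell^{-2\Delta},\qquad \Sigma_c=G_c^{q-1},\qquad b^q=\frac1{\mu(-2\Delta)\mu(2\Delta-2)}=\frac{(1-2\Delta)\tan\pi\Delta}{2\pi}.$$
By (4), $\widehat G_c\widehat\Sigma_c=1$. We also need
$$Z=\frac{f_0(\theta)}{\beta}\,G_c,\qquad f_0(\theta)=2+(\pi-2\theta)\cot\theta,$$
which satisfies $Z\asymp\tau^{-1-2\Delta}$, and the positive number
$$\kappa=\frac{\pi}{\sin2\pi\Delta}-\frac1{2\Delta}+\frac1{1-2\Delta}+\frac1{2-2\Delta}.$$

## 3 Operators arising in the linearized Dyson equation

### 3.1 The operator $L$ and its maximum principle

Linearizing (1) produces the operator
$$L=P+V,\qquad \widehat{P\phi}=P(\omega)\widehat\phi,\qquad P(\omega)=\widehat G(\omega)^{-2},\qquad V=(q-1)G^{q-2}.$$
The next result is the central observation of the paper.

**Proposition 4.** *There is a bounded function $\nu\in\mathcal F$ with*
$$\nu\ge2(q-2)\Sigma^2$$
*such that, if $\phi\in\mathcal F$ is $C^2$ near $\tau\in(0,\beta/2]$,*
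$$L\phi(\tau)=-\phi''(\tau)+\big(P(\omega_1)-\omega_1^2+V(\tau)\big)\phi(\tau)+\int_0^{\beta/2}\nu(t)\Big[2\ell(t)\phi(\tau)-\int_{|\tau-t|}^{\tau+t}\phi\Big]dt.\tag{5}$$

A multiple of $\omega$ in the Fourier coefficients is a distribution supported at the endpoints, and does not appear in (5). In particular, on $(0,\beta)$,
$$LG=q\Sigma,\qquad L\ell=(P(\omega_1)+V)\,\ell.\tag{6}$$

**Corollary 5** (Maximum principle). *Let $0\le r<\beta/2$, and let $\phi\in\mathcal F$ be continuous on $[r,\beta/2]$ and $C^2$ on $(r,\beta-r)$. If $\phi\ge0$ on $[0,r]$ and $L\phi\ge0$ on $(r,\beta/2]$, then $\phi\ge0$.*

### 3.2 The response functions $X$ and $Y$

We introduce
$$Y=\beta\,\partial_\beta G_\beta(\tau),\qquad X=2\Delta G+\tau G'+Y .$$
Thus $X$ is the derivative of $J^{2\Delta}G_{\beta J}(J\tau)$ at $J=1$. For a Lehmann kernel $f$, let
$$U_f(\tau)=\int\frac{\beta E\sinh E\tau}{4\cosh^2(\beta E/2)}\,\rho_f(dE).$$
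This function is smooth and odd on $(-\beta,\beta)$. Proposition 3 gives, on $[0,3\beta/4]$,
$$|U_G^{(j)}|\lesssim\beta^{-j-2\Delta},\qquad|U_\Sigma^{(j)}|\lesssim\beta^{-j-2+2\Delta}.\tag{7}$$

**Proposition 6.** *The pressure is real analytic on $(0,\infty)$, and the following holds.*

*(i) $X\in\mathcal F\cap C^2[0,\beta]$, $X\ge0$, and $LX=0$ on $(0,\beta)$. If $\phi\in\mathcal F\cap C^2[0,\beta]$ and $\phi(0)=0$, then*
$$\langle X,L\phi\rangle=2\Delta\,\phi'(0).\tag{8}$$

*(ii) The function $\Phi=Y+U_G-U_G'(0)\ell$ belongs to $\mathcal F$, and*
$$L\Phi=F:=V\big(U_G-U_G'(0)\ell\big)-U_\Sigma-U_G'(0)P(\omega_1)\ell,\qquad \beta p''(\beta)=-\tfrac12\langle X,F\rangle.\tag{9}$$

*(iii) $|F|\lesssim\tau\beta^{-3+2\Delta}$ and $|\Phi|+|Y|\lesssim\tau\beta^{-1-2\Delta}$.*

Integrating the bound on $Y$ in $\beta$ shows that $G_\beta$ converges to a function $g$ on $(0,\infty)$, with
$$|G_\beta(\tau)-g(\tau)|\lesssim\tau\beta^{-1-2\Delta}.\tag{10}$$
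By Lemma 1, $g$ is completely monotone and the derivatives converge locally uniformly. Hence $X\lesssim1$, and $X\to X_\infty:=2\Delta g+\tau g'\ge0$.

**Proposition 7.** *One has*
$$G_c(\tau)-G_\beta(\tau)=\int_1^\infty J^{2\Delta}X_{\beta J}(J\tau)\,\frac{dJ}J,\tag{11}$$
*and $|\partial_\tau^j(G-G_c)|\lesssim\tau^{-3\Delta-j}$ for $j\le2$.*

### 3.3 The conformal operator $L_c$

Let $L_c=P_c+V_c$, with $P_c(\omega)=\widehat G_c(\omega)^{-2}$ and $V_c=(q-1)G_c^{q-2}$.

**Lemma 8.** *(i) $\nu\asymp\tau^{-4+4\Delta}$ for $\tau\ge1/2$. Let $1<a<2$, and let $\phi\in\mathcal F\cap C^2(0,\beta)$ satisfy $|\phi^{(j)}|\le\tau^{-a-j}$ for $j\le2$. Then, for $\tau\ge1$,*
$$|L\phi|\lesssim\tau^{-a-2+4\Delta},\qquad|L\phi-L_c\phi|\lesssim\tau^{-a-2+3\Delta}.$$

*(ii) $P_c\widehat Z=-\widehat{V_cZ}$. In particular, $L_cZ=0$ on $(0,\beta)$.*

*(iii) There are $\eta\in(0,\Delta)$ and $m>0$ such that*
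$$L_c\,\ell^{-1-2\Delta-\eta}=\ell^{-3+2\Delta-\eta}\big(-m+O(\ell^2/\beta^2)\big).$$

The constant $\kappa$ measures a failure of Parseval's identity at the critical exponents.

**Lemma 9.** *Let $\beta=\pi$. Let $A$ and $\Psi$ be smooth on $(0,\pi)$, and either both symmetric or both antisymmetric about $\pi/2$. Assume that, near $0$,*
$$A=\theta^{-1-2\Delta}h_0,\qquad \Psi=\theta^{2-2\Delta}h_1+\theta^3h_2,$$
*with $h_i$ smooth. Then, summing over odd, respectively even, $k>0$,*
$$\frac2\pi\sum_k\Big(\widehat A\,\widehat{V_c\Psi}-\widehat{V_cA}\,\widehat\Psi\Big)=2\kappa(q-1)b^{q-2}h_0(0)h_1(0).$$

## 4 The Schwarzian regime

### 4.1 The correction to the Green's function

**Proposition 10.** *One has $0\le X\lesssim Z$. There is $\alpha>0$, depending only on $q$, such that $X(\tau)/Z(\tau)\to\alpha$ as $\tau\to\infty$, uniformly in $\beta\ge2\tau$.*

By (11), $G_c-G=Z\int_1^\infty(X/Z)_{\beta J}(J\tau)\,J^{-2}dJ$. This gives our first main result.

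**Theorem 11.** *One has $0\le G_c-G\lesssim Z$. As $\tau\to\infty$, uniformly in $\beta\ge2\tau$,*
$$G_\beta(\tau)=b\Big(\frac{\pi}{\beta\sin\theta}\Big)^{2\Delta}\Big[1-\frac{\alpha+o(1)}{\beta}\big(2+(\pi-2\theta)\cot\theta\big)\Big],\qquad\theta=\frac{\pi\tau}\beta .$$

### 4.2 The specific heat

We define
$$C=\frac{(q-1)\,\kappa\,b^q}{6q}\,\alpha>0.\tag{12}$$

**Theorem 12.** *For every even $q\ge4$, the specific heat satisfies, as $\beta\to\infty$,*
$$\beta^2p''(\beta)=\frac{4\pi^2C}{\beta}\,(1+o(1)).$$
*Consequently, there are constants $e_0$ and $s_0$ such that*
$$p'(\beta)=e_0-\frac{2\pi^2C}{\beta^2}+o(\beta^{-2}),\qquad p(\beta)=e_0\beta+s_0+\frac{2\pi^2C}\beta+o(\beta^{-1}).$$

**Corollary 13.** *Let $\mathcal N_N(\varepsilon)$ be the number of eigenvalues of $H_N$ below $N(-e_0+\varepsilon)$. For every small $\varepsilon>0$, $N^{-1}\log\mathcal N_N(\varepsilon)$ converges almost surely to a number $s(\varepsilon)$, and*
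$$s(\varepsilon)=s_0+2\pi\sqrt{2C\varepsilon}+o(\sqrt\varepsilon)\qquad(\varepsilon\to0).$$

**Remark.** For $q=4$, one has $\kappa=\pi+\frac23$ and $b^4=1/(4\pi)$. The numerical results of [12] correspond to $\alpha\approx0.265$. Then (12) gives $4\pi^2C\approx0.396$, which is the value reported there. These numbers are not used below.

### 4.3 The action of the reparametrization modes

The Green's function is a critical point of the standard bilocal action [11, 12]. After elimination of the self-energy, the quadratic term of this action, per fermion, is
$$S^{(2)}_\beta[\delta G]=-\frac14\mathrm{Tr}\big[(G^{-1}\delta G)^2\big]-\frac{q-1}4\iint_{[0,\beta]^2}G^{q-2}\,\delta G^2 .$$
Here $G(\tau_1-\tau_2)$ and $\delta G(\tau_1,\tau_2)$ act as integral operators on antiperiodic functions, and the trace is computed in the Fourier basis.

To a $\beta$-periodic vector field $\xi$ we associate the mode
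$$\delta_\xi G=\Delta\Big[\xi'(\tau_1)+\xi'(\tau_2)-2\omega_1\big(\xi(\tau_1)-\xi(\tau_2)\big)\cot\omega_1(\tau_1-\tau_2)\Big]G(\tau_1-\tau_2).$$
The factor in front of $G$ is the relative variation of $G_c$ under $\tau\mapsto\tau+\xi(\tau)$.

**Theorem 14.** *Let $u$ be a real trigonometric polynomial on $\mathbb R/\mathbb Z$, and let $\xi(\tau)=\beta u(\tau/\beta)$. As $\beta\to\infty$,*
$$S^{(2)}_\beta[\delta_\xi G]=\frac C2\int_0^\beta\Big(\xi''^2-\Big(\frac{2\pi}\beta\Big)^2\xi'^2\Big)d\tau+o(\beta^{-1}),$$
*with $C$ given by (12).*

The main term is the quadratic part of the Schwarzian action at $\varphi=\tau+\xi$.

## 5 Conclusion

For every even $q\ge4$, one positive number determines the first correction to the Green's function, the linear specific heat, the growth of the entropy above the ground state, and the quadratic cost of reparametrizations. The relations between these quantities are those of the Schwarzian theory.

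In all our statements, the limit $N\to\infty$ is taken first. We do not treat the regime $\beta\asymp N$, where the reparametrization mode fluctuates strongly, nor the action beyond quadratic order.

## 6 Proofs

### 6.1 Proof of Lemma 1 and Proposition 3

Stability under products follows from $2\cosh x\cosh y=\cosh(x+y)+\cosh(x-y)$. On $(0,\beta/2]$,
$$\tfrac14e^{-E\tau}\le k_E\le e^{-E\tau},\qquad 0\le(-1)^jk_E^{(j)}\le E^jk_E .$$
This gives the first two estimates of Lemma 1. For the third, write $\widehat f=2\int_0^{\beta/2}f\sin\omega\tau$. Since $f$ is nonincreasing, the successive half-periods contribute an alternating sum with nonincreasing terms. It is bounded by its first term.

We turn to Proposition 3. By (1),
$$\int\frac{E^2}{\omega^2+E^2}\,\rho_G(dE)=1-\omega\widehat G=\widehat G\widehat\Sigma\le\frac{2\Sigma(0)}{\omega^2}.$$
Letting $\omega\to\infty$ bounds the second moment. Summing the equalities over $\omega$, with $\frac2\beta\sum_\omega\frac{E^2}{\omega^2+E^2}=-k_E'(0)$, gives $-G'(0)=\langle G,\Sigma\rangle$.

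On $\mathrm{Re}\,\omega\ge1$, we have $|\omega^2+E^2|\ge\max(E,|\omega|)$. Hence the analytic function $\widehat G(\omega+\widehat\Sigma)-1$ is bounded there. Its zeros include an arithmetic progression, which violates the Blaschke condition. It therefore vanishes identically.

Given $\tau$, choose a Matsubara frequency $\omega\ge1/\tau$ with $\omega\asymp1/\tau$. Then
$$G(\tau)^q\lesssim\omega^2\widehat G\widehat\Sigma\le\omega^2,$$
so $G\lesssim(1+\tau)^{-2\Delta}$. Lemma 1 yields $\widehat G\lesssim\omega^{2\Delta-1}$ and $\widehat\Sigma\lesssim\omega^{1-2\Delta}$. Together with (1) and $\rho_f([0,\omega])\le2\omega\widehat f(\omega)$, this proves the estimates on $\widehat G$ and on the measures.

Finally, take a Matsubara frequency $\omega\asymp(1+\tau)^{-1}$. For $\Lambda\ge1$,
$$c\,\omega^{2\Delta}\le\omega\widehat G(\omega)\le\rho_G([0,\Lambda\omega])+K\Lambda^{2\Delta-2}\omega^{2\Delta}.$$
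Fixing $\Lambda$ large, we get $G(\tau)\ge\frac14e^{-\Lambda\omega\tau}\rho_G([0,\Lambda\omega])\gtrsim(1+\tau)^{-2\Delta}$. ∎

### 6.2 Proof of Proposition 4 and Corollary 5

For $f,h\in\mathcal F\cap C^2[0,\beta]$, set
$$B(f,h)(\tau)=-2h(\beta/2)f(\tau)+\int_0^{\beta/2}(-h'(s))\big[f(\tau+s)+f(\tau-s)-2f(\tau)\big]ds.\tag{13}$$
Integration by parts gives
$$\omega\widehat h=2h(\beta/2)+2\int_0^{\beta/2}(-h')(1-\cos\omega s)\,ds,\qquad \widehat{f''}=2\omega f(0)-\omega^2\widehat f .$$
The first identity shows that $\widehat{B(f,h)}=-\omega\widehat f\,\widehat h$. Equation (1) therefore becomes
$$B(\Sigma,G)=-G''.$$
Similarly,
$$P(\omega)=(\omega+\widehat\Sigma)^2=\omega^2+4\Sigma(0)-\widehat\nu(\omega)/\omega,\qquad\nu:=2\Sigma''+B(\Sigma,\Sigma).$$
Subtracting the value at $\omega_1$, we find
$$P(\omega)-P(\omega_1)=\omega^2-\omega_1^2+2\int_0^{\beta/2}\nu(t)\Big(\ell(t)-\frac{\sin\omega t}\omega\Big)dt.\tag{14}$$
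This is (5), because $2\sin(\omega t)/\omega$ is the symbol of $\phi\mapsto\int_{\tau-t}^{\tau+t}\phi$ and $\phi$ is odd.

It remains to bound $\nu$ from below. Fix $\tau\le\beta/2$, and let
$$D(s)=\Sigma(\tau+s)+\Sigma(\tau-s)-2\Sigma(\tau).$$

- If $s<\tau$, then $D(s)\ge0$, since $\Sigma$ is convex on $(0,\beta)$.
- If $\tau<s\le\beta/2$, then $\Sigma(\tau-s)=-\Sigma(s-\tau)$. Also $\Sigma(\tau+s)\le\Sigma(s-\tau)$, because $s-\tau\le\min(\tau+s,\beta-\tau-s)$. Hence $D(s)\le-2\Sigma(\tau)$.

Now $\Sigma'=VG'$, and $V$ is nonincreasing on $(0,\beta/2]$. Therefore
$$\begin{aligned}B(\Sigma,\Sigma)-V(\tau)B(\Sigma,G)&=\int_0^{\beta/2}\big(V(s)-V(\tau)\big)(-G'(s))D(s)\,ds+2\Sigma(\tau)\big[V(\tau)G(\tfrac\beta2)-\Sigma(\tfrac\beta2)\big]\\&\ge2\Sigma(\tau)\Big[\int_\tau^{\beta/2}\big(V(\tau)-V(s)\big)(-G'(s))\,ds+V(\tau)G(\tfrac\beta2)-\Sigma(\tfrac\beta2)\Big]\\&=2\Sigma(\tau)\big[V(\tau)G(\tau)-\Sigma(\tau)\big]=2(q-2)\Sigma(\tau)^2 .\end{aligned}$$
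Thus
$$\nu-2(q-2)\Sigma^2\ge2\Sigma''-VG''=VG''+2V'G'\ge0 .$$

For Corollary 5, suppose that $M=\max_{[r,\beta/2]}(-\phi/G)$ is positive. Then $\phi+MG$ is nonnegative and vanishes at some $\tau_0\in(r,\beta/2]$. By (5), $L(\phi+MG)(\tau_0)\le0$. By (6), this quantity is at least $Mq\Sigma(\tau_0)>0$, a contradiction. ∎

### 6.3 Proof of Proposition 6

**Differentiability.** The function $G^J(\tau)=G_{\beta J}(J\tau)$ is a fixed point of
$$\phi\mapsto\frac12+\frac2\beta\sum_\omega\Big[\big(\omega+J^2\widehat{\phi^{q-1}}\big)^{-1}-\omega^{-1}\Big]\sin\omega\tau .$$
This map is analytic near $(J,\phi)=(1,G)$ on $\mathcal F\cap C[0,\beta]$. The linearized fixed point equation involves $1+P^{-1}V$, where $P^{-1}$ is compact. This operator is injective, as one sees by pairing with $V\phi$ and using $P^{-1}\ge0$.

By the implicit function theorem and the continuity stated in Theorem 2, $G^J$ is analytic in $J$. Hence so is $p$. The derivative $\dot G=\partial_JG^J|_{J=1}=Y+\tau G'$ satisfies
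$$P\,\widehat{\dot G}+\widehat{V\dot G}=-2\widehat\Sigma .$$
So $\dot G\in H^2$ and $\dot G(0)=0$. By (14), $\dot G\in C^2[0,\beta]$.

**Proof of (i).** We have $P\widehat G+\widehat{VG}=\omega+q\widehat\Sigma$ and $X=\dot G+2\Delta G$. Hence
$$P\widehat X+\widehat{VX}=2\Delta\,\omega .$$
This gives $LX=0$ on $(0,\beta)$. It also gives (8), since $\phi'(0)=\frac2\beta\sum\omega\widehat\phi$. As $X(0)=\Delta$, Corollary 5 shows that $X\ge0$.

**Proof of (ii).** For a Lehmann kernel $f$, let $\mathsf Df=\int E\partial_Ek_E\,\rho_f(dE)\in\mathcal F$. Direct differentiation gives
$$\mathsf Df=\tau f'-U_f,\qquad\widehat{\mathsf Df}=-\partial_\omega(\omega\widehat f).$$
Since $\rho_G$ has a finite second moment, $\mathsf DG\in C^2[0,\beta]$, and $\mathsf DG(0)=0$.

Equation (1) holds for all $\omega>0$, so we may differentiate it: $-\partial_\omega\widehat G/\widehat G^2=1+\partial_\omega\widehat\Sigma$. It follows that $P\,\mathsf DG=-2\Sigma-\mathsf D\Sigma$. Using $VG'=\Sigma'$, we obtain
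$$L(\dot G-\mathsf DG)=VU_G-U_\Sigma .$$
As $\Phi=\dot G-\mathsf DG-U_G'(0)\ell$, the first identity in (9) follows from (6).

Differentiating $p'(\beta J)=\Delta J\int_0^\beta(G^J)^q$ gives
$$\beta p''=\Delta\langle G,\Sigma\rangle+\langle\dot G,\Sigma\rangle .$$
Identity (8) with $\phi=\dot G$ reads $\langle\dot G+2\Delta G,\Sigma\rangle=-\Delta\dot G'(0)$. With $G'(0)=-\langle G,\Sigma\rangle$, we conclude that
$$\beta p''=-\Delta\big(\dot G'(0)-G'(0)\big)=-\Delta\Phi'(0)=-\tfrac12\langle X,F\rangle .$$

**Proof of (iii).** By (7) and oddness,
$$|U_G-U_G'(0)\ell|\lesssim\tau^3\beta^{-3-2\Delta},\qquad |U_\Sigma|\lesssim\tau\beta^{-3+2\Delta}.$$
Also $V\lesssim\tau^{-2+4\Delta}$ and $P(\omega_1)\asymp\beta^{-2+4\Delta}$. This bounds $F$. By (6), $L\ell\gtrsim\beta^{-2+4\Delta}\ell$. Corollary 5, applied to $K\beta^{-1-2\Delta}\ell\pm\Phi$, bounds $\Phi$, and hence $Y$. ∎

### 6.4 Proof of Proposition 7

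Let $\mathcal G_\beta(\theta)=(\beta/\pi)^{2\Delta}G_\beta(\beta\theta/\pi)$. Then $\beta\partial_\beta\mathcal G_\beta=(\beta/\pi)^{2\Delta}X\ge0$. So $\mathcal G_\beta$ increases to a convex function $\mathcal G\lesssim\sin^{-2\Delta}\theta$. By dominated convergence in (1),
$$\widehat{\mathcal G}(k)\,\widehat{\mathcal G^{q-1}}(k)=1 .$$

Since $X_\infty\ge0$, the function $\tau^{2\Delta}g$ increases to a limit $b_*\in(0,\infty)$. By (10), $\mathcal G=b_*\theta^{-2\Delta}+O(\theta)$. Both $\mathcal G$ and $\mathcal G^{q-1}$ are monotone on $(0,\pi/2]$. The Abelian theorem for sine transforms then gives $b_*^q\,\mu(-2\Delta)\mu(2\Delta-2)=1$ as $k\to\infty$. Thus $b_*=b$.

Write $G_c=b\sin^{-2\Delta}\theta$. The function $v=\mathcal G-G_c$ is continuous and $O(\sin\theta)$, and $\tilde v=\mathcal G^{q-1}-G_c^{q-1}$ is integrable. We have
$$v\tilde v\ge0,\qquad \widehat v\,\widehat{\tilde v}=-\widehat v^{\,2}/(\widehat{\mathcal G}\widehat G_c)\le0 .$$
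Parseval's identity, with Fejér summation, forces $v=0$. Integrating $\beta\partial_\beta\mathcal G_\beta$ proves (11).

Next, (8) with $\phi=\ell$ gives $\int XV\ell\le2\Delta$. Hence $\int_{\tau/2}^\tau X\lesssim\tau^{1-4\Delta}$ for $\tau\ge1$. By (11), the same bound holds for $G_c-G$.

The function $s\mapsto\tau^{2\Delta}(G_c-G)(\tau s)$ is therefore $O(\tau^{-2\Delta})$ in $L^1(\frac12,1)$. By Lemma 1, it is $O(1)$ in $C^5[\frac12,1]$. The Gagliardo–Nirenberg inequality makes it $O(\tau^{-\Delta})$ in $C^2$. For $\tau\le1$, the claimed estimate follows directly from Lemma 1. ∎

### 6.5 Proof of Lemma 8

**Proof of (i).** By symmetry about $\beta/2$, we can rewrite (13) as
$$B(f,h)(\tau)=\int_0^{\tau/2}(-h')\big[f(\tau+s)+f(\tau-s)-2f(\tau)\big]ds-2h(\tfrac\tau2)f(\tau)-\mathrm{p.v.}\!\int_{\tau/2}^{\beta-\tau/2}h'(s)f(\tau-s)\,ds .$$
Suppose that $|f^{(j)}|\le\tau^{-a_1-j}$ and $|h^{(j)}|\le\tau^{-a_2-j}$ for $j\le2$, with $a_1,a_2\in(1,2)$. Then this expression makes sense and
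$$|B(f,h)|\lesssim\tau^{-a_1-a_2}.$$
Indeed, the first bracket is $O(s^2\tau^{-a_1-2})$. On $|s-\tau|<\tau/2$, the oddness of $f$ allows us to replace $h'(s)$ by $h'(s)-h'(\tau)$. Elsewhere, $|f(\tau-s)|\lesssim\tau^{-a_1}$.

Proposition 7 and Lemma 1 give
$$|\partial^j(\Sigma-\Sigma_c)|\lesssim\tau^{-2+\Delta-j},\quad|V-V_c|\lesssim\tau^{-2+3\Delta},\quad\Sigma''\lesssim\tau^{-2}(1+\tau)^{-2+2\Delta}.$$
With $\nu_c=B(\Sigma_c,\Sigma_c)$, we deduce
$$|\nu|+|\nu_c|\lesssim\tau^{-4+4\Delta},\qquad|\nu-\nu_c|\lesssim\tau^{-4+3\Delta}.$$
The lower bound on $\nu$ comes from Proposition 4.

For fixed $k$, we also get $P(k\omega_1)-P_c(k\omega_1)=O(\beta^{-2+3\Delta})$. Multiply (14) by $\beta^{2-4\Delta}$ and let $\beta\to\infty$. By scaling, (14) holds for $P_c$ and $\nu_c$ without the term $\omega^2-\omega_1^2$. So $L_c$ is given by (5), with $P_c,V_c,\nu_c$ and without $-\phi''-\omega_1^2\phi$. For $\phi$ singular at the endpoints, this follows by duality with test functions.

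Under the assumption on $\phi$, the bracket in (5) is

- $O(t^3\tau^{-a-2})$ for $t<\tau/2$,
- $O(t\tau^{-a}+|\tau-t|^{1-a})$ for $t\ge\tau/2$.

Integrating against $t^{-4+4\Delta}$ and $t^{-4+3\Delta}$ gives the two estimates. The local terms satisfy the same bounds for $\tau\ge1$.

**Proof of (ii).** By scaling, take $\beta=\pi$. Let
$$z_s=-s\sin^s\theta+(\theta-\tfrac\pi2)\,\partial_\theta\sin^s\theta=-\tfrac s2f_0\sin^s\theta .$$
Then $Z=b\,z_{-2\Delta}/(\pi\Delta)$ and $V_cZ=b^{q-1}z_{2\Delta-2}/(\pi\Delta)$.

For $s>0$ and $k$ odd, integration by parts gives $\widehat{z_s}=\zeta_s\,\widehat{\sin^s}$, where $\zeta_s=-1-s-k\,\partial_k\log I_s(k)$. Let $\psi=\Gamma'/\Gamma$. By (3) and the reflection formula,
$$\zeta_s(k)=-1-s+\frac k2\Big[\psi\big(1+\tfrac{k+s}2\big)-\psi\big(\tfrac{k-s}2\big)-\pi\tan\frac{\pi s}2\Big].$$
The identity extends in $s$ by analytic continuation. Since $\zeta_{-2-s}=-\zeta_s$, we obtain
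$$\widehat Z/\widehat G_c=-\widehat{V_cZ}/\widehat\Sigma_c .$$
This is (ii), because $\widehat G_c\widehat\Sigma_c=1$.

**Proof of (iii).** Let $M(s)=\mu(s)/\mu(s-2+4\Delta)$ and $s_*=-1-2\Delta$. The functional equations of $\Gamma$ give $M(s_*)=-(q-1)M(-2\Delta)$, and
$$\frac{M'}M(s_*)=\psi(-2\Delta)-\psi(2\Delta-2)-\pi\cot\pi\Delta=-\kappa.\tag{15}$$
Take $s=s_*-\eta$, with $\eta>0$ small. By (4) and $P_c=\widehat\Sigma_c/\widehat G_c$,
$$P_c\,\widehat{\sin^s}=b^{q-2}\frac{M(s)}{M(-2\Delta)}\,\widehat{\sin^{s-2+4\Delta}}+c'\,\widehat{\sin^{s+4\Delta}}+O(k^{-2-2\Delta+\eta})$$
for some $c'\in\mathbb R$. The remainder is summable, and $s+4\Delta<0$. Hence
$$L_c\sin^s=(q-1)b^{q-2}\Big(1-\frac{M(s)}{M(s_*)}\Big)\sin^{s-2+4\Delta}+\,O(\sin^{s+4\Delta}).$$
By (15), the coefficient is negative for small $\eta$. ∎

### 6.6 Proof of Lemma 9

Replace $A$ by $A_\varepsilon=A\sin^\varepsilon\theta$, and let $T_k(\varepsilon)$ be the general term of the series. By (2), $\sum_kT_k(\varepsilon)$ is analytic on $\{\mathrm{Re}\,\varepsilon>0\}\setminus\{1-2\Delta\}$. For large $\varepsilon$, it vanishes by Parseval's identity. It therefore vanishes for small $\varepsilon>0$ as well.

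Put $\gamma=(q-1)b^{q-2}h_0(0)h_1(0)$. By (2), uniformly for small $\varepsilon\ge0$,
$$T_k(\varepsilon)=\gamma\,c(\varepsilon)\,k^{-1-\varepsilon}+O(k^{-2}),$$
where
$$c(\varepsilon)=\mu(s_*+\varepsilon)\mu(2\Delta)-\mu(2\Delta-3+\varepsilon)\mu(2-2\Delta).$$
The relation $\mu(s)\mu(-1-s)=2\pi$ and (15) give $c(\varepsilon)=-2\pi\kappa\varepsilon+O(\varepsilon^2)$. Since $k$ runs with step $2$, we have $\sum_kk^{-1-\varepsilon}\sim1/(2\varepsilon)$. Letting $\varepsilon\to0$, we find $0=-\pi\kappa\gamma+\sum_kT_k(0)$. ∎

### 6.7 Proof of Proposition 10

Write $d(\tau)=\tau^{-3+2\Delta}$. All functions below are defined on $(0,\beta/2]$ and extended by symmetry.

**Step 1: three estimates.** By Lemma 8(i) and (ii),
$$|LZ|\lesssim\tau^{-\Delta}d\qquad(\tau\ge1).\tag{16}$$

Next, let $\Xi=\ell^{-1-2\Delta-\eta}-K\beta^{-1-\eta}G$, with $K$ large. The error $O(\beta^{-2}\tau^{-1+2\Delta-\eta})$ in Lemma 8(iii) is absorbed by $K\beta^{-1-\eta}LG=Kq\beta^{-1-\eta}\Sigma$. With Lemma 8(i), we find a constant $r_0$ such that
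$$|\Xi|\lesssim\tau^{-\eta}Z,\qquad L\Xi\le-c\,\tau^{-\eta}d\quad(\tau\ge r_0).\tag{17}$$

Finally, let $\phi$ be supported in $(0,r]$, with $r\ge1$, and let $\tau\ge2r$. The nonlocal term in (5) is symmetric in $\nu$ and $\phi$, so that
$$L\phi(\tau)=-\int_0^r\phi(s)\Big(\int_{\tau-s}^{\tau+s}\nu\Big)ds,\qquad\int_{\tau-s}^{\tau+s}\nu\asymp s\,\tau^{-4+4\Delta}.\tag{18}$$
In particular, $|\phi|\lesssim(r/\tau)^\eta Z$ implies $|L\phi|\lesssim(r/\tau)^{1-2\Delta}d$ on $\tau\ge2r$.

**Step 2: a barrier.** For $r\ge1$, let
$$W=\mathbf 1_{\tau\ge r}\,(Z-\varepsilon_0r^\eta\,\Xi).$$
We fix $\varepsilon_0$ so small that $0\le W\le2Z$. By (16)–(18), for $\tau\ge\max(2r,r_0)$,
$$LW\ge\big[c\,\varepsilon_0(r/\tau)^\eta-K\tau^{-\Delta}-K(r/\tau)^{1-2\Delta}\big]d .$$
Since $\eta<\Delta<1-2\Delta$, there is a constant $\Lambda_0$ such that $LW\gtrsim(r/\tau)^\eta d$ for $\tau\ge\Lambda_0r$.

Take $r=R/\Lambda_0$ and apply Corollary 5 to $\phi+K\varepsilon W$. For $R\ge\Lambda_0$, and $\phi$ with the regularity required there, we obtain
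$$\phi\ge0\ \text{on }(0,R],\quad L\phi\ge-\varepsilon(R/\tau)^\eta d\ \text{on }\tau>R\quad\Longrightarrow\quad\phi\ge-K\varepsilon Z.\tag{19}$$
Since $X\lesssim1$, we have $K'Z-X\ge0$ on $(0,\Lambda_0]$ for some constant $K'$. Then (16) and (19) give $X\lesssim Z$.

**Step 3: a weak Harnack inequality.** Let $R\ge\Lambda_0$ with $3R<\beta/2$. Assume that $\phi\ge0$ on $(0,2R]$, and that $L\phi\ge-\varepsilon(R/\tau)^\eta d$ for $\tau>2R$. Let $h$ be the mean value of $\phi/Z$ on $[R/2,R]$. We claim that, for a constant $c_0\in(0,1)$,
$$\phi\ge\big(c_0h-K\varepsilon-KhR^{-\Delta}\big)Z\qquad(\tau\ge3R).\tag{20}$$

Let $\chi$ be a smooth cutoff at scale $R$, equal to $0$ for $\tau\le2R$ and to $1$ for $\tau\ge3R$. For $\tau>2R$,
$$L(\phi\mathbf 1_{[R/2,R]})\le-c\,h\,(R/\tau)^{1-2\Delta}d,\qquad L(\chi Z)\le K\big[(R/\tau)^{1-2\Delta}+\tau^{-\Delta}\big]d .$$
The first bound follows from (18). The second follows from Lemma 8(i) if $\tau\le6R$, and from (16) and (18) otherwise.

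Choose $c_0$ small. The function $\phi-\phi\mathbf 1_{[R/2,R]}-c_0h\chi Z$ then satisfies the hypotheses of (19) at radius $2R$, with $\varepsilon$ replaced by $K(\varepsilon+hR^{-\Delta})$. This proves (20).

**Step 4: convergence.** Let $w=X/Z$, which is bounded by Step 2. Let $w_+$ and $w_-$ be its supremum and infimum on $[r,\beta/2]$, and set $\mathrm{osc}(r)=w_+-w_-$. Take $r$ large and $R=r^2$, with $3R<\beta/2$.

The two functions
$$(w_+Z-X)\mathbf 1_{\tau\ge r}\qquad\text{and}\qquad(X-w_-Z)\mathbf 1_{\tau\ge r}$$
are nonnegative, and one of them has $h\ge\mathrm{osc}(r)/2$. Recall that $LX=0$. By (16) and (18), both satisfy, for $\tau>2R$,
$$|L\phi|\lesssim\big[\tau^{-\Delta}+(r/\tau)^{1-2\Delta}\big]d\lesssim R^{-\Delta}(R/\tau)^\eta d .$$
Here we used $\Delta\le1/4$. Thus (20) gives
$$\mathrm{osc}(3r^2)\le(1-c_0/2)\,\mathrm{osc}(r)+Kr^{-2\Delta}.$$
By iteration, $\mathrm{osc}(r)\to0$ as $r\to\infty$, uniformly in $\beta$.

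For fixed $\tau$, $w$ converges as $\beta\to\infty$ to $w_\infty=b^{-1}\tau^{1+2\Delta}X_\infty$. Hence $w_\infty$ has a limit $\alpha$ at infinity. Moreover,
$$\limsup_{\beta\to\infty}\ \sup_{[r,\beta/2]}|w-\alpha|\longrightarrow0\qquad(r\to\infty).$$
This is the stated uniform convergence.

**Step 5: positivity.** The function $X_\infty$ is nonnegative and real analytic. It is not identically zero, because $g$ is positive and bounded. So $w_\infty$ has a positive mean value $h_\infty$ on $[R/2,R]$, for every $R$.

Fix $R$ with $KR^{-\Delta}\le c_0/2$. Apply (20) to $\phi=X$ with $\varepsilon=0$, and let $\beta\to\infty$. We obtain $\alpha\ge c_0h_\infty/2>0$. ∎

### 6.8 Proof of Theorem 12 and Corollary 13

We rescale to the circle of length $\pi$. We multiply $G,Y,U_G,\Phi$ by $(\beta/\pi)^{2\Delta}$, and $U_\Sigma,F$ by $(\beta/\pi)^{2-2\Delta}$.

By (7), every sequence $\beta\to\infty$ has a subsequence along which the rescaled $U_G$ and $U_\Sigma$ converge in $C^\infty[0,3\pi/4]$, to smooth odd functions. By Propositions 7 and 10, the rescaled $Y=X-2\Delta G-\tau G'$ tends to $-2\Delta(1-\theta\cot\theta)G_c$. Thus the rescaled $\Phi$ and $F$ converge pointwise, with the uniform bound $K\sin\theta$, to symmetric functions $\Phi_c$ and $F_c$. These are smooth on $(0,\pi)$, and near $0$
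$$\Phi_c=-2\Delta(1-\theta\cot\theta)G_c+\theta^3h_2,\qquad F_c=\theta^{1+4\Delta}h_3+(\text{smooth odd function}),$$
with $h_2,h_3$ smooth. Passing to the limit in $L\Phi=F$ gives
$$P_c\widehat\Phi_c+\widehat{V_c\Phi_c}=\widehat F_c .$$

By (2), $\widehat F_c=O(k^{-2-4\Delta})$. The sine series of $F_c$ therefore converges in $C^1$, and can be paired with $Z$ term by term. We now apply Lemma 8(ii), and then Lemma 9 with $h_0(0)=b$ and $h_1(0)=-2\Delta b/3$:
$$\langle Z,F_c\rangle=\frac2\pi\sum_k\Big(\widehat Z\,\widehat{V_c\Phi_c}-\widehat{V_cZ}\,\widehat\Phi_c\Big)=-\frac43\Delta\kappa(q-1)b^q=-\frac{8C}{\alpha}.$$
This value does not depend on the subsequence.

The rescaled integrand of $\langle X,F\rangle$ is dominated by $K\sin^{-2\Delta}\theta$. Hence (9) and Proposition 10 give
$$\beta p''(\beta)=-\frac12\Big(\frac\pi\beta\Big)^2\big(\alpha\langle Z,F_c\rangle+o(1)\big)=\frac{4\pi^2C+o(1)}{\beta^2}.$$
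Two integrations complete the proof of Theorem 12.

For Corollary 13, note that $\log\mathrm{Tr}\,e^{-\beta H_N}$ is $O(\sqrt N)$-Lipschitz in the Gaussian coefficients. Gaussian concentration, the Borel–Cantelli lemma and convexity show that, almost surely, $N^{-1}\log\mathrm{Tr}\,e^{-\beta H_N}\to p(\beta)$ for all $\beta>0$.

For small $\varepsilon$, Theorem 12 provides a large $\beta$ with $p'(\beta)=e_0-\varepsilon$, and $p''>0$ beyond it. Chebyshev's inequality gives
$$\limsup N^{-1}\log\mathcal N_N(\varepsilon)\le p(\beta)-\beta p'(\beta).$$
For $\beta'>\beta$, the differentiability of $p$ implies that the Gibbs distribution of $H_N/N$ concentrates at $-p'(\beta')<-e_0+\varepsilon$. The lower limit is therefore at least $p(\beta')-\beta'p'(\beta')$. Letting $\beta'\downarrow\beta$, we obtain
$$s(\varepsilon)=p(\beta)-\beta p'(\beta)=s_0+\frac{4\pi^2C}\beta+o(\beta^{-1}),\qquad\varepsilon=\frac{2\pi^2C+o(1)}{\beta^2}.$$
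Eliminating $\beta$ concludes the proof. ∎

### 6.9 Proof of Theorem 14

**Reduction to one mode.** Both quadratic forms are invariant under translations, and both vanish on constants. It is therefore enough to take $u(x)=\sin(2\pi nx)/(2\pi n)$ with $n\ge1$. The claimed value is then $\pi^2C(n^2-1)/\beta$.

For this choice,
$$\delta_\xi G=\cos\big(n\omega_1(\tau_1+\tau_2)\big)\,(yG)(\tau_1-\tau_2),$$
where
$$y=2\Delta\Big(\cos n\theta-\frac{\sin n\theta\cot\theta}n\Big)=-\frac{2\Delta}3(n^2-1)\theta^2+O(\theta^4)$$
is a trigonometric polynomial. In the Fourier basis, and after rescaling, $S_\beta^{(2)}[\delta_\xi G]=-\frac\pi8\,\mathfrak h[\mathcal G_\beta]$, with
$$\mathfrak h[\mathcal G]=\frac2\pi\sum_k\frac{\widehat{y\mathcal G}(k)^2}{\widehat{\mathcal G}(k+n)\,\widehat{\mathcal G}(k-n)}+(q-1)\int_0^\pi y^2\mathcal G^q .$$
The sum runs over $k>0$ with $k+n$ odd, and $\widehat{\mathcal G}$ is odd in $k$.

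**Expansion.** Let $\lambda=\pi/\beta$, and let $G_c$ and $Z$ now refer to the circle of length $\pi$. By Theorem 11, $v=G_c-\mathcal G_\beta$ satisfies $0\le v\lesssim\lambda Z$, and $v/\lambda\to\alpha Z$ pointwise. Hence
$$|\widehat v(k)|\lesssim\lambda k^{2\Delta},\qquad|\widehat{yv}(k)|\lesssim\lambda .$$
By Lemma 1, $|\partial^j(y\mathcal G_\beta)|\lesssim\theta^{2-2\Delta-j}$. Splitting at $\theta\asymp1/k$ and integrating by parts gives $|\widehat{y\mathcal G_\beta}(k)|\lesssim k^{2\Delta-3}$. The same bound holds for $G_c$.

By Proposition 3, $\widehat{\mathcal G}_\beta(k)\asymp k^{2\Delta-1}$ for $k\lesssim\beta$, and $\widehat{\mathcal G}_\beta(k)\asymp\beta^{2\Delta}/k$ for $k\gtrsim\beta$. So the terms with $k>\beta$ contribute $O(\beta^{-3})$ to $\mathfrak h[\mathcal G_\beta]$ and to $\mathfrak h[G_c]$. For $k\le\beta$, the corresponding terms differ by $O(\lambda k^{-1-2\Delta})$. Dominated convergence, in the sum and in the integral, yields
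$$\mathfrak h[\mathcal G_\beta]=\mathfrak h[G_c]-\lambda\alpha\,\mathfrak h'[Z]+o(\lambda),\tag{21}$$
where $\mathfrak h'[Z]$ is the termwise derivative at $G_c$ in the direction $Z$.

**Evaluation.** We use the reparametrization invariance of the conformal equation, as in [12]. Let
$$\mathcal R_af=2a\cos(n\theta)f+n^{-1}\sin(n\theta)f',\qquad \widehat f_\pm=\widehat f(k\pm n),\qquad u_\pm=\Delta-\tfrac12\mp\tfrac k{2n}.$$
Integration by parts and analytic continuation give
$$\widehat{\mathcal R_\Delta f}=u_+\widehat f_++u_-\widehat f_-,\qquad\widehat{\mathcal R_{1-\Delta}f}=-u_-\widehat f_+-u_+\widehat f_- .$$
In particular,
$$\frac{\widehat{\mathcal R_\Delta f}}{\widehat f_+\widehat f_-}=\frac{u_+}{\widehat f_-}+\frac{u_-}{\widehat f_+}.\tag{22}$$

Set $\phi=yG_c=\mathcal R_\Delta G_c$ and $P_n=1/(\widehat G_{c,+}\widehat G_{c,-})$. We have $1/\widehat G_c=\widehat\Sigma_c$ and $\mathcal R_{1-\Delta}\Sigma_c=V_c\phi$. So (22) gives
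$$P_n\widehat\phi=-\widehat{V_c\phi}.\tag{23}$$
By Parseval's identity, $\mathfrak h[G_c]=0$.

Let $\dot P_n$ and $\dot V$ be the derivatives of $P_n$ and $V_c$ in the direction $Z$, and let $A=\mathcal R_\Delta Z$. By Lemma 8(ii), the derivative of $1/\widehat G_c$ is $\widehat{V_cZ}$. Moreover, $\mathcal R_{1-\Delta}(V_cZ)=V_cA+\dot V\phi$. Differentiating (22), we therefore get
$$\dot P_n\widehat\phi+\widehat{\dot V\phi}=-P_n\widehat A-\widehat{V_cA}.\tag{24}$$

In $\mathfrak h'[Z]$, the terms coming from the variation of $y\mathcal G$ cancel by (23). The function $\dot V\phi$ is integrable and $\widehat\phi$ is summable, so Parseval's identity applies to the remaining integral. With (23) and (24),
$$\mathfrak h'[Z]=\frac2\pi\sum_k\widehat\phi\,\big(\dot P_n\widehat\phi+\widehat{\dot V\phi}\big)=\frac2\pi\sum_k\Big(\widehat A\,\widehat{V_c\phi}-\widehat{V_cA}\,\widehat\phi\Big).$$
Near $0$, we have $A\sim-b\,\theta^{-1-2\Delta}$ and $\phi\sim-\frac{2\Delta}3(n^2-1)\,b\,\theta^{2-2\Delta}$. Lemma 9 gives
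$$\mathfrak h'[Z]=\tfrac43\Delta\kappa(q-1)b^q(n^2-1)=\frac{8C(n^2-1)}\alpha .$$
Inserting this in (21), we conclude that
$$S^{(2)}_\beta[\delta_\xi G]=\frac{\pi^2C(n^2-1)}\beta+o(\beta^{-1}).\qquad∎$$
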